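\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,framed,times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\eps}{\epsilon}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bN}{\boldsymbol{N}}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bZ}{\boldsymbol{Z}}
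\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\Window}{\textup{\texttt{WindowEstimator}}}

\title{Estimation of Entropy in Small Space \\ with Optimal Sample Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aliakbarpour et al.~(NeurIPS 2022) estimate the entropy of a distribution on $k$ symbols to within $\pm\eps$ from a stream of $O(k\log^4(1/\eps)/\eps^2)$ i.i.d.\ samples with $O(1)$ words of memory, and conjecture that only $\polylog(1/\eps)$ factors can be saved. We give a new algorithm and a matching lower bound. For a constant $C$ and every memory size of $m\ge C\log(k/\eps)$ bits, the sample complexity is
\[
\Theta\left(\frac{k}{m\eps^2}+\frac{k}{\eps\log\min\{m,k\}}+\frac{\log^2k}{\eps^2}\right).
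\]
The conjecture is therefore false for fixed $\eps$, where $O(1)$ words and $O(k/\log\log k)$ samples suffice, and true whenever $\log k\le\polylog(1/\eps)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{streaming algorithm} for a statistical problem sees independent samples from an unknown distribution one at a time, and can keep only a short summary of them. Information that it discards has to be made up for with more samples. This exchange of memory for samples has been studied for density estimation \cite{GM07}, property testing \cite{CLM10,DGKR19}, collision probability \cite{CMVW16} and parity learning \cite{Raz19}, among other problems.

We study it for the Shannon entropy of a distribution $\DD$ on $[k]=\{1,\dots,k\}$. Let $n^*(k,\eps,m)$ be the least number of samples with which a randomized one-pass algorithm with $m$ bits of memory can, for every $\DD$, estimate the entropy to within $\pm\eps$ with probability $2/3$. With unlimited memory the answer is $\Theta\big(\frac{k}{\eps\log k}+\frac{\log^2k}{\eps^2}\big)$ \cite{VV17,JVHW15,WY16}. Acharya, Bhadane, Indyk and Sun \cite{ABIS19} showed that $O(1)$ words\footnote{A word consists of $\Theta(\log(k/\eps))$ bits, as in \cite{ABIS19,AMNW22}.} are enough given $O(k\log^2(1/\eps)/\eps^3)$ samples. Aliakbarpour, McGregor, Nelson and Waingarten \cite{AMNW22} lowered this to $O(k\log^4(1/\eps)/\eps^2)$, which to our knowledge is the best bound so far, and conjectured that it is tight up to $\polylog(1/\eps)$ factors. This leaves the question: \emph{how many samples does a given amount of memory actually require?}

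\paragraph{Our Contribution.}
We answer the question up to a constant factor. There is a constant $C$ such that for all $k\ge2$, $\eps\le1/256$ and $m\ge C\log(k/\eps)$,
\begin{equation}\label{eq:main}
n^*(k,\eps,m)=\Theta\left(\frac{k}{m\eps^2}+\frac{k}{\eps\log\min\{m,k\}}+\frac{\log^2k}{\eps^2}\right).
\end{equation}
The upper bound is Theorem~\ref{thm:upper} and the lower bound is Theorem~\ref{thm:lower}. For any large enough constant number of words, the optimal sample complexity is thus
\begin{equation}\label{eq:words}
\Theta\left(\frac{k}{\eps^2\log(k/\eps)}+\frac{k}{\eps\log\log(k/\eps)}+\frac{\log^2k}{\eps^2}\right).
\end{equation}
This removes the factor $\log^4(1/\eps)$ from the bound of \cite{AMNW22} and saves a further factor that tends to infinity with $k$. For fixed $\eps$ it is $\Theta(k/\log\log k)$, so a sublinear number of samples is possible in constant space and the conjecture fails as stated. The conjectured rate $k/\eps^2$ is nevertheless correct to within a factor $O(\log(k/\eps))$. Another consequence of \eqref{eq:main} is that, for fixed $\eps$, matching the sample complexity of unlimited memory requires $k^{\Omega(1)}$ bits.

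We note three related lines of work. Diakonikolas, Gouleakis, Kane and Rao \cite{DGKR19} prove that testing uniformity at distance $\delta$ takes $\Omega(k/(m\delta^2))$ samples, and prove a stronger bound when $m$ is at least a power of $k$. By Pinsker's inequality the former gives $n^*=\Omega(k/(m\eps))$. Berg, Ordentlich and Shayevitz \cite{BOS24} minimize the number of memory states of an entropy estimator; their algorithm uses $\tilde O(k^c)$ samples for any $c>1$. Finally, estimating the empirical entropy of a worst-case stream is a different problem, which needs nearly $1/\eps^2$ bits \cite{CCM10}.

\paragraph{Overview of Approach.}
The algorithms of \cite{ABIS19,AMNW22} follow one symbol at a time and spend a word on its name. We restrict attention to a small random subset of the alphabet. Names within the subset are short, so at the most expensive scale $m$ bits can follow $\Omega(m)$ symbols at once. We apply this to the series $H(\DD)=\sum_j\mu_j/j$, where $\mu_j$ is the expected probability mass missed by $j$ samples. Its first $O(k/\eps)$ terms suffice (Section~\ref{sec:simple}). We can also stop a factor $r$ earlier and extrapolate the remainder with a polynomial of degree $O(r)$. This multiplies a variance by $2^{O(r)}$, and following many symbols at once pays for $r=\Theta(\log m)$ (Section~\ref{sec:extrapolate}).

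For the lower bound (Section~\ref{sec:lower}), let symbol $i$ arrive at rate $\lambda_i$, and view the law of the memory state as a function of $\lambda$. We prove that for a one-pass algorithm, the $d$-th derivatives of this function in single rates are controlled by the $(d-1)$-st derivatives at earlier times. Iterating bounds all of them in terms of $m$, with no dependence on $k$. It follows that priors on the rates with $O(\log m)$ matching moments are hard to distinguish, which gives the middle term of \eqref{eq:main}. The same bound, together with an argument from communication complexity, shows that each block of $k$ samples adds only $O(m)$ to the Fisher information about a parameter that controls the entropy. This gives the first term.

\section{A Simple Algorithm and Its Analysis}\label{sec:simple}

Write $p_i$ for the probability of $i$ under $\DD$. We measure entropy in nats, which changes $\eps$ by a constant factor, and write $\log$ for the base-$2$ logarithm. In Sections~\ref{sec:simple} and~\ref{sec:extrapolate} we pad the alphabet so that $k$ is a power of two, and we fix $\eps\in(0,1)$ and an integer $m$ with $2\le m\le k$. Expanding $\ln(1/p_i)$ in powers of $1-p_i$ gives an identity used for entropy estimation in \cite{Zha12,MS14}:
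\begin{equation}\label{eq:series}
H(\DD)=\sum_{j\ge1}\frac{\mu_j}{j},\qquad\text{where }\ \mu_j=\sum_{i=1}^kp_i(1-p_i)^j .
\end{equation}

\subsection{An Estimator for a Window of the Series}

Let $t$ be a power of two with $1\le t\le16k/\eps$. Figure~\ref{fig:window} estimates an arbitrary linear combination of $\mu_t,\dots,\mu_{2t-1}$. Its parameters are
\[
\kappa=\min\{k,t\},\qquad \ell=1+|\log(t/k)|,
\]
and a sampling rate $\rho\in\{1,\frac12,\frac14,\dots\}$, the smallest for which $\rho\kappa\ge\min\{\kappa,\max\{1,m/\ell\}\}$. Then $\rho k$ and $s=\rho t$ are positive integers, and
\begin{equation}\label{eq:rho}
\rho\kappa\le2\max\{1,m/\ell\},\qquad \frac1{\rho\kappa}\le\frac1\kappa+\frac\ell m .
\end{equation}

\begin{figure}[t]
\begin{framed}
\noindent Subroutine $\Window(\DD,t,w)$

\smallskip
\noindent\textbf{Input:} Samples from $\DD$, a power of two $t$, and real weights $w_t,\dots,w_{2t-1}$.

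\noindent\textbf{Output:} An estimate $\bZ$ of $\sum_{j=t}^{2t-1}w_j\mu_j$.
\begin{enumerate}
\item Identify $[k]$ with the field of $k$ elements. Choose a uniformly random bijection of the form $\pi(x)=ax+b$ with $a\neq0$, and let $\bS=\pi^{-1}([\rho k])$.
\item\label{step:store} Read $t$ samples, and let $\bA$ count those that lie in $\bS$. Store the first $\min\{\bA,s\}$ of the samples lying in $\bS$ as a multiset.
\item\label{step:delete} Read $2t-1$ more samples $\bY_1,\dots,\bY_{2t-1}$. On reading $\bY_j$, delete all copies of it from the multiset, and let $\bB_j$ be the size of what remains.
\item Using a running sum kept during Step~\ref{step:delete}, return
\[
\bZ=\frac{\max\{1,\bA/s\}}{s}\sum_{j=t}^{2t-1}w_j\bB_j .
\]
\end{enumerate}
\end{framed}
\caption{The estimator for one window.}\label{fig:window}
\end{figure}

Subsampling an alphabet by hashing is a standard device; see \cite{GT01}, and \cite{CIW23} for symmetric functions of a stream. Storing one batch of samples and streaming another past it is also the structure of the tester in \cite{DGKR19}. Here the cap $s$ keeps the memory bounded even when $\bS$ contains heavy symbols, and the factor $\max\{1,\bA/s\}$ removes the bias that the cap would cause.

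\begin{lemma}\label{lem:window}
The output of $\Window$ has mean $\sum_jw_j\mu_j$. With $W=\sum_j|w_j|$,
\[
\Var[\bZ]\le\frac{4W^2}{t^2}\left(\kappa+\frac{\kappa^2\ell}{m}\right).
\]
\end{lemma}

We prove this in Appendix~\ref{app:variance}. Appendix~\ref{app:bits} checks that both algorithms built from this subroutine run in $O(m+\log(k/\eps))$ bits with total rounding error at most $\eps/4$. Until then we use exact arithmetic. The first algorithm gives the following.

\begin{theorem}\label{thm:simple}
For $2\le m\le k$, there is a randomized one-pass algorithm with $O(m+\log(k/\eps))$ bits of memory that estimates $H(\DD)$ to within $\pm\eps$, with probability at least $2/3$, from
$O\big(\frac{k}{m\eps^2}+\frac k\eps+\frac{\log^2k}{\eps^2}\big)$ samples.
\end{theorem}

\subsection{Adding Up the Windows}

\begin{lemma}\label{lem:prefix}
Let $N\le16k/\eps$ be a power of two. Calls to $\Window$ that read $O\big(N+\frac k{m\eps^2}+\frac{\log^2k}{\eps^2}\big)$ samples in total give an unbiased estimate of $\sum_{j<N}\mu_j/j$ with variance at most $\eps^2/24$.
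\end{lemma}

\begin{proof}
For $t=1,2,4,\dots,N/2$ use the weights $w_j=1/j$, so that $W\le1$, and let $v_t$ be the variance of one call. We always have $\kappa^2/t=k2^{1-\ell}$. For $t>k$ we also have $\kappa/t=2^{1-\ell}\le(k/m)\ell2^{1-\ell}$. Lemma~\ref{lem:window} therefore gives
\[
t\,v_t\le4\cdot\ind\{t\le k\}+16\,\frac km\,\ell\,2^{-\ell}\le32a_t^2,
\qquad\text{where } a_t=\ind\{t\le k\}+\sqrt{k/m}\;2^{-\ell/4}.
\]
Each value of $\ell$ occurs at most twice, so $\bar a=\sum_ta_t=O(\log k+\sqrt{k/m})$. We allocate repetitions as in multilevel Monte Carlo \cite{Gil08}: for each $t$, average $n_t=\lceil768\,\bar a\,a_t/(t\eps^2)\rceil$ independent calls, and add the averages. The variance is $\sum_tv_t/n_t\le\sum_t\eps^2a_t/(24\bar a)=\eps^2/24$. The number of samples is at most $\sum_t3tn_t=O(N+\bar a^2/\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Apply Lemma~\ref{lem:prefix} with the least power of two $N\ge4k/\eps$. Since $p(1-p)^j\le1/(ej)$, the omitted terms of \eqref{eq:series} total at most $\sum_{j\ge N}k/(ej^2)\le k/N\le\eps/4$. Rounding costs another $\eps/4$. By Chebyshev's inequality the estimate is within $\eps/2$ of its mean with probability at least $2/3$.
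\end{proof}

\section{Optimal Sample Complexity via Extrapolation}\label{sec:extrapolate}

The term $k/\eps$ in Theorem~\ref{thm:simple} is the length of the longest window. In this section we shorten that window by a factor $\Theta(\log m)$.

\begin{theorem}\label{thm:upper}
For $2\le m\le k$, there is a randomized one-pass algorithm with $O(m+\log(k/\eps))$ bits of memory that estimates $H(\DD)$ to within $\pm\eps$, with probability at least $2/3$, from
\[
O\left(\frac{k}{m\eps^2}+\frac{k}{\eps\log m}+\frac{\log^2k}{\eps^2}\right)
\]
samples.
\end{theorem}

The idea is to replace the whole tail of \eqref{eq:series} by a single window with suitable weights.

\begin{lemma}\label{lem:tail}
Let $N=rh$ for positive integers $r$ and $h$. There are weights $w_N,\dots,w_{2N-1}$ with $\sum_j|w_j|\le7^r$ such that for every $\DD$,
\[
\left|\sum_{j\ge N}\frac{\mu_j}{j}-\sum_{j=N}^{2N-1}w_j\mu_j\right|\le\frac{2k}{Nr}.
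\]
\end{lemma}

\paragraph{Comparison to related work:}
Polynomials of degree $r$ that reduce bias at the price of a factor $2^{O(r)}$ in variance are the basis of the estimators of \cite{JVHW15,WY16}. Those estimators see the counts of all $k$ symbols and take $r=\Theta(\log k)$. The algorithm of \cite{AMNW22} corrects the bias for a single symbol with a Taylor polynomial. Our polynomial is in the variable $(1-p_i)^h$, so it is enough to know which stored symbols have reappeared, and we never classify symbols as heavy or light.

\paragraph{The algorithm:}
Let $r$ be the largest power of two that is at most $\max\{1,(\log m)/16\}$. Then $r=\Theta(\log m)$ and $49^rr^2\le2^{8r}\le256\sqrt m$. Let $N$ be the least power of two that is at least $8k/(\eps r)$. Since $r^2\le k$, we have $N\ge r$, so $r$ divides $N$. The algorithm returns the sum of two estimates:
\begin{enumerate}
\item the estimate of $\sum_{j<N}\mu_j/j$ from Lemma~\ref{lem:prefix};
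\item the average of $\lceil C_0(1+1/(\eps m))\rceil$ independent calls to $\Window(\DD,N,w)$, where $w$ comes from Lemma~\ref{lem:tail} and $C_0$ is a large constant.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $\kappa\le k$ and $m\le k$, Lemma~\ref{lem:window} bounds the variance of one call in the second step by
\[
8\cdot49^r\cdot\frac{k^2\ell}{N^2m}\le\frac{49^rr^2}{8}\cdot\frac{\eps^2\ell}{m}\le\frac{32\,\eps^2\ell}{\sqrt m}.
\]
Here $\ell=O(\log m+\log(1/\eps))=O(\sqrt m+1/\sqrt\eps)$, so $\ell/\sqrt m=O(1+1/(\eps m))$. For large $C_0$ the second estimate thus has variance at most $\eps^2/24$, and the output has variance at most $\eps^2/12$. It is within $\eps/2$ of its mean with probability at least $2/3$. Its bias is at most $2k/(Nr)\le\eps/4$, and rounding adds at most $\eps/4$. The second step reads $O(N+N/(\eps m))$ samples. As $N=O(k/(\eps\log m))$, the total for the two steps is as claimed.
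\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Let $\mathcal T_r$ be the Chebyshev polynomial of degree $r$. It satisfies $\mathcal T_r(1)=1$, $\mathcal T_r'(1)=r^2$, and $|\mathcal T_r|\le1$ on $[-1,1]$. Define
\[
F(y)=\frac{1-\mathcal T_r(2y-1)}{2r^2(1-y)},\qquad
P(y)=\frac{1-F(y)}{1-y},\qquad
R(y)=\int_0^yx^rP(x)\,dx .
\]
Then $F$ is a polynomial with $F(1)=1$, and $0\le F(y)\le1/(r^2(1-y))$ on $[0,1)$. Hence $P$ is a polynomial too, and $R(y)=\sum_{d=r+1}^{2r-1}c_dy^d$. Put $w_{dh}=c_d$ and let all other weights be zero, so that $\sum_jw_j\mu_j=\sum_ip_iR((1-p_i)^h)$.

Write $|Q|_1$ for the sum of the absolute values of the coefficients of a polynomial $Q$. The Chebyshev recurrence gives $|\mathcal T_r(2y-1)|_1\le7^r$. Exact division of a polynomial of degree at most $r$ by $1-y$ replaces its coefficients by partial sums, and so multiplies $|\cdot|_1$ by at most $r$. Thus $|F|_1\le7^r/r$, $|P|_1\le r+7^r$, and $|R|_1\le|P|_1/(r+1)\le7^r$.

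For the error, fix $p\in(0,1]$ and let $y=(1-p)^h$. For each $d\ge r$, the sum of $(1-p)^j/j$ over $dh\le j<(d+1)h$ lies between $y^{d+1}/(d+1)$ and $y^d/d$. Therefore
\[
0\le\sum_{j\ge N}\frac{(1-p)^j}{j}-\sum_{d>r}\frac{y^d}{d}\le\frac{y^r}{r}\le\frac{e^{-Np}}{r}\le\frac1{Nrp}.
\]
Next, $\sum_{d>r}y^d/d=\int_0^yx^r/(1-x)\,dx$ and $y\le1/(1+hp)$, so
\[
0\le\sum_{d>r}\frac{y^d}{d}-R(y)=\int_0^y\frac{x^rF(x)}{1-x}\,dx
\le\frac1{r^2}\int_0^y\frac{dx}{(1-x)^2}=\frac{y}{r^2(1-y)}\le\frac1{Nrp}.
\]
Add the two displays, multiply by $p$, and sum over the nonzero values $p=p_i$.
\end{proof}

\section{A Matching Lower Bound via Fisher Information}\label{sec:lower}

In this section an $m$-bit algorithm is any procedure that holds a state in $\{0,1\}^m$ between samples. Its updates and its output may be randomized, and may depend arbitrarily on $k$, $\eps$ and the position in the stream. We make no attempt to optimize constants.

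\begin{theorem}\label{thm:lower}
Let $k\ge2$, $\eps\le1/256$ and $m\ge\log(k/\eps)$. If an $m$-bit algorithm reads $n$ samples and, for every $\DD$ on $[k]$, estimates $H(\DD)$ to within $\pm\eps$ with probability at least $2/3$, then
\[
n=\Omega\left(\frac{k}{m\eps^2}+\frac{k}{\eps\log\min\{m,k\}}+\frac{\log^2k}{\eps^2}\right).
\]
\end{theorem}

Together with Theorem~\ref{thm:upper}, applied with parameter $\Theta(\min\{m,k\})$, this proves \eqref{eq:main}. To get \eqref{eq:words}, take $m=\Theta(\log(k/\eps))$. If this exceeds $k$, then $k=O(1/\eps)$, and in both formulas the last term absorbs the middle one.

\paragraph{Continuous time:}
Fix an algorithm as in the theorem; clearly $n\ge1$. An \emph{automaton} has a finite state set $V$, a start state, and a stochastic transition matrix $K_i$ for each symbol $i$. Two automata simulate the algorithm, each freezing after $n$ samples. The first stores the algorithm's memory and the number of samples read. The second stores the histogram of the samples, and produces its output by running the algorithm on them in a uniformly random order. We use whichever is smaller, so that
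\[
\ln|V|\le\beta:=\min\{m+\ln(n+1),\ k\ln(n+1)\},\qquad\text{and }\beta\ge1.
\]
We feed the automaton independent Poisson processes, with symbol $i$ arriving at rate $\lambda_i\ge0$. Let $\bM_t$ be its state at time $t$, and let $\Lambda=\sum_i\lambda_i$. The successive symbols are i.i.d.\ with law $\lambda/\Lambda$. If $\Lambda T\ge200n$, then by Chebyshev's inequality at least $n$ of them arrive by time $T$ with probability at least $0.99$. This gives the following.

\begin{fact}\label{fact:poisson}
If $\Lambda T\ge200n$, then the output computed from $\bM_T$ is within $\eps$ of $H(\lambda/\Lambda)$ with probability at least $0.65$.
\end{fact}

We prove one lemma for each term of the theorem. The first is known \cite{WY16}, and we include its short proof. Below, $k_0\ge8$ is a large absolute constant.

\begin{lemma}\label{lem:two-point}
$n=\Omega(\log^2k/\eps^2)$.
\end{lemma}

\begin{lemma}\label{lem:moments}
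If $k\ge k_0$, $\eps\ge1/k$ and $n\le k^3$, then $n=\Omega\big(k/(\eps\log(2\beta))\big)$.
\end{lemma}

\begin{lemma}\label{lem:fisher}
If $k\ge8$, then $1+n/k=\Omega\big(1/(\beta\eps^2)\big)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
All three terms are $O(k/\eps^2)$. So we may assume $n\le k/\eps^2$, which gives $\beta=O(m)$. Lemma~\ref{lem:two-point} yields the last term, and also the whole theorem if $k<k_0$. Let $k\ge k_0$.

If $\eps<1/k$, the middle term is $O(1/\eps^2)$. Otherwise $n\le k^3$ and $\log(2\beta)=O(\log\min\{m,k\})$, and Lemma~\ref{lem:moments} yields the middle term.

If $m\eps^2$ is below a small enough constant, Lemma~\ref{lem:fisher} yields the first term. Otherwise the first term is $O(k/(\eps\sqrt m))$, which the middle term absorbs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two-point}]
Consider the distribution $(1-\alpha,\frac{\alpha}{k-1},\dots,\frac{\alpha}{k-1})$ for $\alpha\in[\frac14,\frac13]$. The derivative of its entropy in $\alpha$ is $\ln((k-1)(1-\alpha)/\alpha)\ge\ln k$. So the algorithm distinguishes $\alpha=\frac14$ from $\alpha=\frac14+3\eps/\ln k$ with advantage $1/3$. The Kullback--Leibler divergence between these two distributions is $O(\eps^2/\log^2k)$, and Pinsker's inequality gives the claim.
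\end{proof}

\subsection{Bounding Derivatives of the State Distribution}\label{sec:derivatives}

The results of this subsection hold for any start state. Let the row vector $f_t$ be the law of $\bM_t$. With $G_i=K_i-\mathrm{Id}$ and $G=\sum_i\lambda_iG_i$, we have $f_t=f_0e^{tG}$, which is an entire function of $\lambda$. Denote its Taylor coefficients in a single rate by
\[
f^{(d)}_{i,t}=\frac1{d!}\,\frac{\partial^df_t}{\partial\lambda_i^d}.
\]
Let $\bN_i$ be the number of arrivals of $i$ by time $t$. The law $q_{i,j}$ of $\bM_t$ given $\bN_i=j$ does not depend on $\lambda_i$, and
\begin{equation}\label{eq:mixture}
f_t=\sum_{j\ge0}e^{-\lambda_it}\frac{(\lambda_it)^j}{j!}\,q_{i,j}.
\end{equation}
In particular, if $\lambda_i>0$, then every $f^{(d)}_{i,t}$ vanishes outside the support of $f_t$. We measure a vector $x$ of this kind, associated with time $t$, by the norm
\[
\|x\|=\Big(\sum_{v:f_t(v)>0}\frac{x(v)^2}{f_t(v)}\Big)^{1/2}
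=\sup\big\{\langle x,g\rangle:\ \langle f_t,g^2\rangle\le1\big\}.
\]
This is at least the $\ell_1$ norm $|x|_1$. Let $I\subseteq[k]$ be any set with $\lambda_i\in[\frac12,1]$ for all $i\in I$; the other rates are arbitrary. Both remaining lemmas rest on the next bound, which does not depend on $|I|$.

\begin{lemma}\label{lem:derivatives}
For all $t\ge0$, $d\ge2$ and $c\in[-1,1]^I$,
\[
\Big\|\sum_{i\in I}c_if^{(d)}_{i,t}\Big\|^2\le16\,\beta\,e^{92t}\,\frac{(2t)^{d-1}}{(d-1)!}.
\]
\end{lemma}

The proof uses two claims. The first exploits the single pass, through the variance identity for Markov semigroups (see, e.g., \cite{BGL14}). The second exploits the size of the memory. It is the standard level-one inequality, and bounds of this kind on the Fisher information of a short message or state appear in \cite{BHO20,WWD26}.

\begin{claim}\label{cl:one-pass}
For all $d\ge1$ and $c\in\mathbb R^I$,
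\[
\Big\|\sum_{i\in I}c_if^{(d)}_{i,t}\Big\|^2\le2\int_0^t\sum_{i\in I}c_i^2\,\big\|f^{(d-1)}_{i,s}\big\|^2\,ds .
\]
\end{claim}

\begin{proof}
Fix $g\colon V\to\mathbb R$ with $\langle f_t,g^2\rangle\le1$, and let $g_s=e^{(t-s)G}g$. Then
\begin{align*}
\frac{d}{ds}\langle f_s,g_s^2\rangle
&=\langle f_s,\ G(g_s^2)-2g_s\cdot Gg_s\rangle\\
&=\sum_{i=1}^k\lambda_i\sum_{v,v'}f_s(v)K_i(v,v')\big(g_s(v')-g_s(v)\big)^2
\ \ge\ \frac12\sum_{i\in I}\langle f_s,(G_ig_s)^2\rangle,
\end{align*}
by Jensen's inequality. Hence $\int_0^t\sum_{i\in I}\langle f_s,(G_ig_s)^2\rangle\,ds\le2$.

Taking Taylor coefficients in $\frac{d}{ds}f_s=f_sG$ gives $\frac{d}{ds}f^{(d)}_{i,s}=f^{(d)}_{i,s}G+f^{(d-1)}_{i,s}G_i$. So $\frac{d}{ds}\langle f^{(d)}_{i,s},g_s\rangle=\langle f^{(d-1)}_{i,s},G_ig_s\rangle$. As $f^{(d)}_{i,0}=0$,
\[
\Big\langle\sum_{i\in I}c_if^{(d)}_{i,t},\,g\Big\rangle
=\int_0^t\sum_{i\in I}\ \sum_{v:f_s(v)>0}\frac{c_if^{(d-1)}_{i,s}(v)}{\sqrt{f_s(v)}}\cdot\sqrt{f_s(v)}\,(G_ig_s)(v)\,ds .
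\]
Apply the Cauchy--Schwarz inequality jointly in $(s,i,v)$ and take the supremum over $g$.
\end{proof}

\begin{claim}\label{cl:level-one}
Let $\bxi$ be a random vector with independent mean-zero coordinates in $[-L,L]$. If $\bM$ is any random variable taking at most $e^\beta$ values, then $\sum_i\E\big[\E[\bxi_i\mid\bM]^2\big]\le2L^2\beta$.
\end{claim}

\begin{proof}
Let $a=\E[\bxi\mid\bM=v]$, with Euclidean norm $|a|$. By Jensen's inequality and Hoeffding's lemma,
\[
\Pr[\bM=v]\,e^{|a|^2/L^2}\le\E\big[e^{\langle a,\bxi\rangle/L^2}\big]\le e^{|a|^2/(2L^2)}.
\]
So $|a|^2\le2L^2\ln(1/\Pr[\bM=v])$. Average over $v$, and use that $\bM$ has entropy at most $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:derivatives}]
Let $E_d(t)=\sum_{i\in I}\|f^{(d)}_{i,t}\|^2$. Claim~\ref{cl:one-pass}, applied to one index at a time, gives $E_d(t)\le2\int_0^tE_{d-1}(s)\,ds$. In particular $E_1(t)\le2kt$. By iterating, we get for $d\ge2$
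\begin{equation}\label{eq:iterate}
\max\Big\{E_d(t),\ \Big\|\sum_{i\in I}c_if^{(d)}_{i,t}\Big\|^2\Big\}
\le2\int_0^t\frac{(2(t-s))^{d-2}}{(d-2)!}\,E_1(s)\,ds .
\end{equation}
It thus suffices to show $E_1(t)\le16\beta e^{92t}$.

Claim~\ref{cl:level-one} does not bound $E_1$ directly, because Poisson variables are unbounded. We compare $f^{(1)}_{i,t}$ with $b_{i,t}$, defined as $\partial f_t/\partial\lambda_i$ at the point where $\lambda_i$ is replaced by $0$ and the other rates are unchanged. By \eqref{eq:mixture} and by Taylor expansion, respectively,
\begin{equation}\label{eq:b}
b_{i,t}=t\,(q_{i,1}-q_{i,0})
\qquad\text{and}\qquad
b_{i,t}=f^{(1)}_{i,t}+\sum_{d\ge2}d\,(-\lambda_i)^{d-1}f^{(d)}_{i,t}.
\end{equation}
The first formula says that $b_{i,t}(v)=\E[\bxi_i\ind\{\bM_t=v\}]$ for
\[
\bxi_i=e^{\lambda_it}\big(\lambda_i^{-1}\ind\{\bN_i=1\}-t\,\ind\{\bN_i=0\}\big).
\]
For $i\in I$ these variables are independent, have mean zero, and satisfy $|\bxi_i|\le2e^{2t}$. Claim~\ref{cl:level-one} gives $\sum_{i\in I}\|b_{i,t}\|^2\le8\beta e^{4t}$.

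Now use the second formula, the Cauchy--Schwarz inequality with $\sum_{d\ge2}d^22^{2-d}=22$, and \eqref{eq:iterate}:
\[
\sum_{i\in I}\|f^{(1)}_{i,t}-b_{i,t}\|^2\le22\sum_{d\ge2}2^{d-2}E_d(t)\le44\int_0^te^{4(t-s)}E_1(s)\,ds .
\]
Together these show $e^{-4t}E_1(t)\le16\beta+88\int_0^te^{-4s}E_1(s)\,ds$. By Gr\"onwall's inequality, $e^{-4t}E_1(t)\le16\beta e^{88t}$.
\end{proof}

\subsection{Priors with Matching Moments}

We use the hard priors of Wu and Yang \cite{WY16}, with an extra atom at $1$ that provides the set $I$ for Lemma~\ref{lem:derivatives}. Their construction is in Appendix~\ref{app:priors}.

\begin{claim}\label{cl:priors}
Let $r\ge1$ be an integer and $\eta=1/(8r^2)$. There are probability measures $\nu_0,\nu_1$ on $\{0\}\cup[\eta,1]$ that have mean $\eta$, have the same first $r+1$ moments, each give mass at least $\eta/2$ to the point $1$, and satisfy $\int x\ln x\,d(\nu_1-\nu_0)\ge\eta/6$.
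\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Take $r=\lceil\log\beta\rceil+30$ in Claim~\ref{cl:priors}. Since $n\le k^3$, we have $r=O(\log k)$. Set
\[
T=\frac r{100},\qquad \bar\Lambda=\frac{(k-1)\eta}{24\eps},\qquad \lambda_k=\bar\Lambda-(k-1)\eta .
\]
For $\tau\in[0,1]$, draw $\lambda_1,\dots,\lambda_{k-1}$ independently from $\nu_\tau=(1-\tau)\nu_0+\tau\nu_1$. Let $\Phi(\tau)=\E_\lambda[f_T]$ be the resulting law of $\bM_T$.

\emph{The laws $\Phi(0)$ and $\Phi(1)$ are close.} By the product rule, $\Phi'(\tau)=\sum_{i<k}\E_\lambda[\Delta_i]$, where $\Delta_i$ is the integral of $f_T$ over its $i$-th rate against $\nu_1-\nu_0$. Let $I=\{i<k:\lambda_i=1\}$. Since $\Delta_i$ does not depend on $\lambda_i$,
\[
\Phi'(\tau)=\frac1{\nu_\tau(\{1\})}\,\E_\lambda\Big[\sum_{i\in I}\Delta_i\Big].
\]
For $i\in I$, expanding around $\lambda_i=1$ gives $\Delta_i=\sum_d\delta_df^{(d)}_{i,T}$ with $\delta_d=\int(x-1)^d\,d(\nu_1-\nu_0)$. Here $|\delta_d|\le1$, and $\delta_d=0$ for $d\le r+1$. We have $e^{46T}\le2^r$, and $(2T)^j/j!\le(2eT/j)^j\le16^{-j}$ for $j>r$. So for every $\lambda$, Lemma~\ref{lem:derivatives} gives
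\[
\Big|\sum_{i\in I}\Delta_i\Big|_1\le4\sqrt\beta\cdot2^r\sum_{j>r}4^{-j}=\frac43\sqrt\beta\,2^{-r}.
\]
Now $\nu_\tau(\{1\})\ge1/(16r^2)$, $\sqrt\beta\le2^{r/2-15}$ and $r^22^{-r/2}\le5$. Hence $|\Phi'(\tau)|_1<0.01$ for all $\tau$, and $|\Phi(1)-\Phi(0)|_1<0.01$.

\emph{The entropies are far apart.} We have $H(\lambda/\Lambda)=\ln\Lambda-\Psi/\Lambda$ with $\Psi=\sum_{i\le k}\lambda_i\ln\lambda_i$. For $\tau\in\{0,1\}$, the mean of $\Lambda$ is $\bar\Lambda$. Let $\Psi_\tau$ be the mean of $\Psi$, and put $H_\tau=\ln\bar\Lambda-\Psi_\tau/\bar\Lambda$. Then
\[
H_0-H_1\ge\frac{(k-1)\eta}{6\bar\Lambda}=4\eps .
\]
Both $\Lambda$ and $\Psi$ have variance at most $k/4$. So with probability at least $0.99$, both are within $10\sqrt k$ of their means. For large $k$ we have $1\le\lambda_k\le\bar\Lambda\le k^2$, so $|\Psi_\tau|\le\bar\Lambda\ln\bar\Lambda+(k-1)\eta\ln(1/\eta)=O(\bar\Lambda\log k)$. If $k_0$ is large enough, then on the above event $\Lambda\ge\bar\Lambda/2$ and
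\[
|H(\lambda/\Lambda)-H_\tau|=O\Big(\frac{\sqrt k\log k}{\bar\Lambda}\Big)=O\Big(\frac{\eps\log^3k}{\sqrt k}\Big)\le\frac\eps2 .
\]

Suppose $\bar\Lambda T\ge400n$. By Fact~\ref{fact:poisson}, under prior $\tau\in\{0,1\}$ the output is within $3\eps/2$ of $H_\tau$ with probability at least $0.64$. The two target intervals are disjoint, which contradicts $|\Phi(1)-\Phi(0)|_1<0.01$. Hence $n>\bar\Lambda T/400=\Omega(k/(\eps r))$.
\end{proof}

\subsection{Fisher Information per Unit of Time}

For Lemma~\ref{lem:fisher} we use a random sign perturbation in the style of Paninski \cite{Pan08}:
\[
\lambda_i=\tfrac34+\sigma\theta_i,\qquad\theta\in\{\pm1\}^k\text{ uniform},\qquad\sigma\in[\tfrac18,\tfrac14].
\]
All rates lie in $[\frac12,1]$, so Section~\ref{sec:derivatives} applies with $I=[k]$. We show that $\sigma$ is hard to estimate from the final state even for a referee who is told $\theta$. For the automaton started in state $u$ and run for one unit of time, let
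\[
J(\theta,\sigma,u)=\|\partial f_1/\partial\sigma\|^2=\Big\|\sum_i\theta_if^{(1)}_{i,1}\Big\|^2,
\qquad J^*(\theta,\sigma)=\max_{u\in V}J(\theta,\sigma,u).
\]
The maximum allows the state at the start of a time unit to depend on $\theta$ in any way.

\begin{claim}\label{cl:unit}
For every $\sigma\in[\frac18,\frac14]$, we have $\E_\theta[J^*(\theta,\sigma)]=O(\beta)$.
\end{claim}

We first deduce the lemma from the claim.

\begin{proof}[Proof of Lemma~\ref{lem:fisher}]
Let $T=\lceil400n/k\rceil$, so that Fact~\ref{fact:poisson} applies. Let $\sigma_0=\frac18$ and $\sigma_1=\frac18+32\eps\le\frac14$. For fixed $\theta$, let $\delta(\theta)$ be the total variation distance between the laws of $\bM_T$ under $\sigma_0$ and $\sigma_1$.

For fixed $\theta$, the states $\bM_0,\bM_1,\dots,\bM_T$ form a Markov chain whose transition matrix $P_\sigma=e^G$ has the same support for all $\sigma$. We have
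\[
\frac{\partial f_T(v)}{\partial\sigma}=\E\Big[\ind\{\bM_T=v\}\sum_{t=1}^T\frac{\partial}{\partial\sigma}\ln P_\sigma(\bM_{t-1},\bM_t)\Big].
\]
The summands are martingale differences with conditional variances $J(\theta,\sigma,\bM_{t-1})$. Hence $|\partial f_T/\partial\sigma|_1\le\sqrt{TJ^*(\theta,\sigma)}$. Integrating over $\sigma$ and using Claim~\ref{cl:unit} with Jensen's inequality,
\begin{equation}\label{eq:tv}
\E_\theta[\delta(\theta)]=O(\eps\sqrt{T\beta}).
\end{equation}

On the other hand, let $\alpha$ be the fraction of coordinates with $\theta_i=1$. Since $k\ge8$, Chebyshev's inequality gives $\alpha\in[\frac14,\frac34]$ with probability at least $\frac12$. Fix such a $\theta$ and write $\lambda_\pm=\frac34\pm\sigma$. The symbols with $\theta_i=1$ have total probability $z=\alpha\lambda_+/(\alpha\lambda_++(1-\alpha)\lambda_-)$, and the entropy is $H=z\ln\frac{\alpha k}{z}+(1-z)\ln\frac{(1-\alpha)k}{1-z}$. Then
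\[
\frac{dH}{dz}=-\ln\frac{\lambda_+}{\lambda_-}\le-\ln\frac75<-\frac13,
\qquad
\frac{dz}{d\sigma}\ge\frac32\,\alpha(1-\alpha)\ge\frac9{32}.
\]
So the entropies at $\sigma_0$ and $\sigma_1$ differ by at least $3\eps$, and Fact~\ref{fact:poisson} forces $\delta(\theta)\ge0.3$. Thus $\E_\theta[\delta(\theta)]\ge0.15$, and \eqref{eq:tv} gives $T=\Omega(1/(\beta\eps^2))$.
\end{proof}

To prove the claim, we discard the higher derivatives using Lemma~\ref{lem:derivatives}. What remains resembles estimating a correlation between the stream and $\theta$. For that part we adapt an idea of Hadar, Liu, Polyanskiy and Shayevitz \cite{HLPS19}, who use common randomness to reduce a nonzero correlation to the independent case.

\begin{proof}[Proof of Claim~\ref{cl:unit}]
By \eqref{eq:b} and Lemma~\ref{lem:derivatives}, for all $\theta$ and $u$,
\[
\Big\|\sum_i\theta_i\big(f^{(1)}_{i,1}-b_{i,1}\big)\Big\|
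\le\sum_{d\ge2}d\left(16\beta e^{92}\frac{2^{d-1}}{(d-1)!}\right)^{1/2}=O(\sqrt\beta).
\]
It remains to show that $\E_\theta\big[\max_u\|\sum_i\theta_ib_{i,1}\|^2\big]=O(\beta)$.

A Poisson variable with mean in $[\frac12,1]$ takes each of the values $0$ and $1$ with probability more than $\frac14$. For fixed $\theta$, we can therefore generate the arrivals in $[0,1]$ as follows. Choose a uniformly random set $\bU\subseteq[k]$ and uniform signs $\bZ\in\{\pm1\}^{\bU}$. A symbol $i\in\bU$ does not arrive if $\bZ_i=-1$, and arrives once, at a uniform time, if $\bZ_i=1$. Each symbol $i\notin\bU$ independently follows the residual law that makes its overall law Poisson with rate $\lambda_i$. By the first formula in \eqref{eq:b},
\[
\sum_i\theta_ib_{i,1}(v)=4\,\E\big[\langle\theta_{\bU},\bZ\rangle\,\ind\{\bM_1=v\}\big].
\]
Let $\bzeta=\E[\bZ\mid\bM_1,\bU]$ and $C_u=\E[\bzeta\bzeta^\top\mid\bU]$, for the start state $u$. By Jensen's inequality,
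\begin{equation}\label{eq:quadratic}
\Big\|\sum_i\theta_ib_{i,1}\Big\|^2=16\,\E\Big[\E[\langle\theta_{\bU},\bZ\rangle\mid\bM_1]^2\Big]\le16\,\E_{\bU}\big[\theta_{\bU}^\top C_u\theta_{\bU}\big].
\end{equation}

Now fix $\bU=U$ and the coordinates of $\theta$ outside $U$. The joint law of $(\bZ,\bM_1)$ does not depend on $\theta_U$, so neither does $C_u$. Moreover $0\preceq C_u\preceq\E[\bZ\bZ^\top]=\mathrm{Id}$, and $\tr C_u\le2\beta$ by Claim~\ref{cl:level-one}. With a standard Gaussian vector $\bgamma$, and using $\cosh x\le e^{x^2/2}$,
\[
\E_{\theta_U}\big[e^{\theta_U^\top C_u\theta_U/4}\big]
=\E_{\bgamma}\E_{\theta_U}\big[e^{\langle C_u^{1/2}\bgamma,\theta_U\rangle/\sqrt2}\big]
\le\E_{\bgamma}\big[e^{\bgamma^\top C_u\bgamma/4}\big]
=\det\big(\mathrm{Id}-\tfrac12C_u\big)^{-1/2}\le e^{\beta}.
\]
The last step uses $-\ln(1-x/2)\le x$ on $[0,1]$. Summing over the at most $e^\beta$ states $u$ and applying Jensen's inequality gives $\E_{\theta_U}[\max_u\theta_U^\top C_u\theta_U]\le8\beta$. By \eqref{eq:quadratic}, $\E_\theta\big[\max_u\|\sum_i\theta_ib_{i,1}\|^2\big]\le128\beta$.
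\end{proof}

\section{Conclusions}

We determined the sample complexity of one-pass entropy estimation, up to a constant factor, for every memory size from a constant number of words upward. Memory enters in two ways. It divides the cost $k/\eps^2$ of controlling the variance by $m$, and it divides the cost $k/\eps$ of controlling the bias only by $\log m$.

Lemma~\ref{lem:derivatives} makes no reference to entropy, and it would be interesting to use it to find the tradeoffs for support size and for distance to uniformity. Its proof needs the memory state to be a Markov process, which fails if the algorithm may read the same samples again. We leave open whether \eqref{eq:main} remains true for a constant number of passes.

\appendix

\section{Mean and Variance of \texttt{WindowEstimator}}\label{app:variance}

We use the following observation twice. Suppose that a random subset $\bS$ of a finite set contains each element with probability $q$, and each pair of distinct elements with the same probability $q'\le q^2$. Then for all reals $x_i$,
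\begin{equation}\label{eq:sampling}
\Var\Big[\sum_{i\in\bS}x_i\Big]=(q-q')\sum_ix_i^2-(q^2-q')\Big(\sum_ix_i\Big)^2\le q\sum_ix_i^2 .
\end{equation}
This applies to a uniformly random subset of a given size, and to the set $\bS$ of Figure~\ref{fig:window} with $q=\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $\bN_i$ count the occurrences of $i$ among the $t$ samples of Step~\ref{step:store}, and let
\[
\bphi_i=\sum_{j=t}^{2t-1}w_j\,\ind\big\{i\notin\{\bY_1,\dots,\bY_j\}\big\}.
\]
The set $\bS$, the samples of Step~\ref{step:store}, and $\bY$ are independent. The quantity $\sum_jw_j\bB_j$ is the sum of $\bphi_i$ over the stored samples $i$, with multiplicity. We have $\E[\bphi_i^2]\le W^2e^{-tp_i}$. Since $(x+x^2)e^{-x}\le\min\{1,x\}$ for $x\ge0$,
\begin{equation}\label{eq:gamma}
\Gamma:=\E\Big[\sum_i\bN_i^2\bphi_i^2\Big]\le W^2\sum_i(tp_i+t^2p_i^2)e^{-tp_i}\le W^2\kappa .
\end{equation}
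We average out the randomness in three stages, passing from $\bZ$ through
\[
\bZ_1=\frac1s\sum_{i\in\bS}\bN_i\bphi_i\qquad\text{and}\qquad\bZ_2=\frac1t\sum_{i=1}^k\bN_i\bphi_i .
\]

First condition on $\bS$, $\bN$ and $\bY$. If $\bA\le s$, then $\bZ=\bZ_1$. Otherwise, by exchangeability, the stored samples are a uniformly random $s$-subset of the $\bA$ samples in $\bS$. In both cases $\bZ$ has conditional mean $\bZ_1$, and by \eqref{eq:sampling} its conditional variance is at most $(\bA/s^3)\sum_{i\in\bS}\bN_i\bphi_i^2$. When $\bN_i\ge1$,
\[
\E_{\bS}[\bA\,\ind\{i\in\bS\}]\le\rho\bN_i+\rho^2t=\rho(\bN_i+s)\le2\rho s\bN_i .
\]
So this stage contributes at most $2\rho\Gamma/s^2$ to the variance.

Next condition on $\bN$ and $\bY$ only. Then $\bZ_1$ has mean $\bZ_2$, and by \eqref{eq:sampling} this stage contributes at most $\rho\Gamma/s^2$.

Finally, given $\bY$, the variable $\bZ_2$ is an average of $t$ independent terms. Its conditional variance is at most $\frac1t\sum_ip_i\bphi_i^2$. Its conditional mean is $\sum_jw_j\bL_j$, where $\bL_j=\sum_ip_i\ind\{i\notin\{\bY_1,\dots,\bY_j\}\}$. Since $\E[\bL_j]=\mu_j$, the estimator is unbiased. The indicators in $\bL_j$ have nonpositive covariances, because $1-p_i-p_{i'}\le(1-p_i)(1-p_{i'})$. Hence $\Var[\bL_j]\le\sum_ip_i^2e^{-tp_i}$ for $j\ge t$. The triangle inequality for standard deviations and \eqref{eq:gamma} give
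\[
\Var[\bZ_2]\le\frac{W^2}{t^2}\sum_i(tp_i+t^2p_i^2)e^{-tp_i}\le\frac{W^2\kappa}{t^2}.
\]
Adding the three contributions and using $s=\rho t$, we obtain $\Var[\bZ]\le4W^2\kappa/(\rho t^2)$. The lemma now follows from \eqref{eq:rho}.
\end{proof}

\section{Bit Complexity of the Algorithms}\label{app:bits}

Calls to $\Window$ run one after another and reuse their memory. The pair $(a,b)$ takes $O(\log k)$ bits. So does arithmetic in the field, including an exhaustive search for an irreducible polynomial. Repetition counts are needed only up to a constant factor, and are recomputed when required.

We store the multiset through its image under the bijection $\pi$, which lies in $[\rho k]$. Suppose it has $x\ge1$ distinct elements, so that $x\le\min\{\rho k,s\}=\rho\kappa$. List them in increasing order, and write each gap and each multiplicity in a self-delimiting code that spends $O(1+\log z)$ bits on the integer $z$. The gaps sum to at most $\rho k$ and the multiplicities to at most $\rho t$. By concavity the total length is
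\[
O\Big(x\ln\frac{e\rho k}{x}+x\ln\frac{e\rho t}{x}\Big).
\]
This expression increases with $x$ on $[1,\rho\kappa]$. So by \eqref{eq:rho} the length is $O(\rho\kappa\ell)=O(m+\log(k/\eps))$. An insertion or deletion is carried out by copying the list.

The weights $1/j$ are computed as they are needed. In Lemma~\ref{lem:tail}, the polynomial $2r^2P$ has integer coefficients of $O(r)$ bits each. The Chebyshev recurrence and two rounds of partial sums compute all of them in $O(r^2)=O(m)$ bits. Each $c_d$ is one of them divided by $2r^2d$.

There are $O(1)$ other counters and running sums, each of magnitude $\poly(k/\eps)$, and $\poly(k/\eps)$ arithmetic operations are performed on them. An error in a weight or a running sum is amplified by at most $\poly(k/\eps)$ in the output. Keeping $O(\log(k/\eps))$ fractional bits therefore makes the total rounding error at most $\eps/4$.

\section{Construction of the Priors}\label{app:priors}

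The use of duality and the change of measure below follow \cite{WY16}.

\begin{proof}[Proof of Claim~\ref{cl:priors}]
Suppose a polynomial $P$ of degree at most $r$ satisfies $|P(x)-\ln x|\le\delta$ on $[\eta,1]$. Let $Q(x)=P(x)-P(x/2)-\ln2$ and $B=\max_{[0,1]}|Q|$. Then $B\ge|Q(0)|=\ln2$, while $|Q|\le2\delta$ on $[2\eta,1]$. Markov's inequality for polynomials gives $|Q'|\le2r^2B$ on $[0,1]$. Hence $B\le2\delta+4\eta r^2B=2\delta+B/2$, and so $\delta\ge(\ln2)/4>1/6$.

By the Hahn--Banach and Riesz theorems, there is a signed measure $\omega$ on $[\eta,1]$ of total variation $1$ that annihilates all polynomials of degree at most $r$ and has $\int\ln x\,d\omega\ge1/6$. Write $\omega=\omega_1-\omega_0$ for its Jordan decomposition. Both parts have mass $1/2$. For $\tau\in\{0,1\}$, let $\nu_\tau$ consist of the measure $(\eta/x)\,\omega_\tau(dx)$, an additional atom of mass $\eta/2$ at $1$, and an atom at $0$ with the remaining mass. The remaining mass is nonnegative, since the first two parts have total mass at most $1/2+\eta/2$.

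Each $\nu_\tau$ has mean $\eta/2+\eta/2=\eta$. For $1\le j\le r+1$, the $j$-th moments differ by $\eta\int x^{j-1}\,d\omega=0$. Finally, $\int x\ln x\,d(\nu_1-\nu_0)=\eta\int\ln x\,d\omega\ge\eta/6$.
\end{proof}

\end{document}
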